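# Lower bounds for extended formulations with arbitrary convex constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study descriptions of a polytope as the projection of an intersection of convex sets. The number of variables is unrestricted, and the sets need not be semialgebraic or closed. Each set is measured only by its *height*, the length of its longest chain of faces. The correlation polytope $\mathrm{COR}(n)$, an affine copy of the cut polytope, has dimension $d=n(n+1)/2$, so one constraint of height $d$ describes it. We prove that if every constraint has height at most $(1-\varepsilon)d$, then $\exp(\Omega(\varepsilon^4n))$ constraints are needed. For heights $o(n^2)$ the bound is $(3/2)^{n-o(n)}$. This covers any mixture of convex polynomial inequalities of any degree, $p$-norm cones of any dimension, exponential cones, semidefinite blocks of order $o(n^2)$, and arbitrary convex constraints on $o(n^2)$ variables. In addition, we show that the perfect matching polytope needs $2^{\Omega(n)}$ convex polynomial inequalities, although $O(n^4)$ constraints of height two describe it.

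## 1 Introduction

Yannakakis [21] began the systematic study of linear programs whose feasible region projects onto a given combinatorial polytope. Fiorini, Massar, Pokutta, Tiwary and de Wolf [10] proved that such programs have exponential size for the cut and correlation polytopes. Kaibel and Weltge [12] gave a short proof of the bound $(3/2)^n$, and Rothvoss [19] proved an exponential bound for the perfect matching polytope.

Gouveia, Parrilo and Thomas [11] extended the framework to arbitrary convex cones. For the semidefinite cone, Lee, Raghavendra and Steurer [14] showed that the cut polytope needs size $2^{n^{\Omega(1)}}$. Convex programs use many other constraints, however, such as convex polynomials, $p$-norms, entropies and hyperbolic polynomials. This raises the question whether *some* kind of convex constraint, simpler than the cut polytope itself, gives a small exact formulation.

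We answer this question negatively. The height of a convex set is the length of its longest chain of nonempty faces. A convex polynomial inequality has height at most one, whatever its degree and number of variables. A second-order cone has height two, and a semidefinite block of order $h$ has height $h$. A polytope of dimension $d$ has height $d$, so no lower bound can hold once constraints of height $d$ are allowed. Our main result, Theorem 2, shows that for the correlation polytope an exponential bound holds all the way up to this limit:

> If every constraint in a formulation of $\mathrm{COR}(n)$ has height at most $(1-\varepsilon)\dim \mathrm{COR}(n)$, then there are at least $\exp(2^{-18}\varepsilon^4n)$ constraints.

The proof colours each pair of disjoint subsets of $\{1,\dots,n\}$ by a constraint. Certain configurations in one colour force a long chain of faces in that constraint. We find them in two ways. A counting argument gives the bound $(3/2)^{n-o(n)}$ for heights $o(n^2)$, and an entropy argument reaches the sharp threshold.

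We also show that convex polynomial inequalities can be linearized without loss when the faces to be described intersect pairwise. This transfers Rothvoss's bound to such inequalities. The transfer fails for norm cones, of which $O(n^4)$ describe the matching polytope. Thus constraints of bounded height distinguish matchings from cuts, which linear constraints do not.

The closest earlier work is that of Fawzi and Parrilo [9] and of Saunderson [20]. Fawzi and Parrilo proved that $\mathrm{COR}(n)$ needs exponentially many semidefinite blocks of fixed order $h$. Their base is $(1-3^{-h})^{-1/h}$, improved to $\sqrt{9/7}$ for $h=2$, so their bound is trivial beyond logarithmic $h$. Building on Fawzi [8] and Averkov [1], Saunderson used the length of chains of faces to rule out lifts of neighborly cones over products of arbitrary simple cones. We take this measure from his paper. His argument uses Ramsey's theorem, and for polytopes it gives bounds at most logarithmic in the number of vertices. To our knowledge, no superpolynomial bound for the cut polytope was known for arbitrary constraints of bounded height.

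Our counting lemma combines the induction of Kaibel and Weltge [12] with Pajor's proof of the Sauer–Shelah lemma [16]. It refines the ternary case of a bound of Karpovsky and Milman [13]. The auxiliary variables and the use of Hellinger distance in the entropy argument come from Bar-Yossef, Jayram, Kumar and Sivakumar [3]. Information-theoretic methods were applied to linear formulations in [5, 4].

Section 2 fixes notation. Section 3 defines height and relates it to the vertices and valid inequalities of a polytope. Section 4 proves the two lower bounds, and Section 5 transfers them to other polytopes. Section 6 treats matchings, and Section 7 concludes.

## 2 Preliminaries

Let $[n]=\{1,\dots,n\}$ with $n\ge1$. We identify a subset of $[n]$ with its characteristic vector. Entropy $H$, mutual information $\mathrm I$ and relative entropy $\mathrm{KL}$ use natural logarithms.

A *face* of a convex set $C\subseteq\mathbb R^N$ is a convex subset $F\subseteq C$ that contains both endpoints of every segment in $C$ whose relative interior meets $F$. We use the following standard facts [18, §18].

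- An intersection of faces is a face.
- Every face satisfies $F=C\cap\operatorname{aff}F$.
- The smallest face containing a point $y\in C$ is
$$F_C(y)=\{z\in C \mid y+s(y-z)\in C\text{ for all sufficiently small }s>0\}.\tag{1}$$
- A nonempty face $F$ equals $F_C(y)$ for every $y$ in its relative interior.

**Definition 1.** A *formulation* of a polytope $P$ is a representation
$$P=\pi(Q),\qquad Q=E\cap C_1\cap\dots\cap C_m,$$
where $E\subseteq\mathbb R^N$ is an affine subspace, $\pi$ is an affine map, and $C_1,\dots,C_m\subseteq\mathbb R^N$ are convex. The sets $C_t$ are its *constraints*.

Neither the variables nor the linear equations are counted. If $P$ has positive dimension, then $m\ge1$.

### 2.1 The correlation polytope

The correlation polytope is
$$\mathrm{COR}(n)=\operatorname{conv}\{aa^T\mid a\in\{0,1\}^n\}.$$
It has dimension $d=n(n+1)/2$. For $b\subseteq[n]$, let
$$\ell_b(X)=1-\sum_{i\in b}X_{ii}+\sum_{i,j\in b,\ i<j}X_{ij}.$$
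At a vertex we have
$$\ell_b(aa^T)=\tfrac12\,(|a\cap b|-1)(|a\cap b|-2).\tag{2}$$
So $\ell_b\ge0$ is valid on $\mathrm{COR}(n)$. These are clique inequalities of Padberg [15]. We will use that (2) is positive when $a\cap b=\emptyset$ and zero when $|a\cap b|\in\{1,2\}$.

## 3 Convex constraints and their height

**Definition 2 (Height).** The *height* $\operatorname{ht}(C)$ of a nonempty convex set $C$ is the largest $h$ for which there are nonempty faces $F_0\subsetneq F_1\subsetneq\dots\subsetneq F_h$ of $C$.

Dimension increases strictly along such a chain, so $\operatorname{ht}(C)\le\dim C$.

**Lemma 1.** *Let $C\subseteq\mathbb R^N$ be nonempty.*

1. *If $C=\Lambda^{-1}(K)$ for an affine map $\Lambda$ and a convex set $K$, then $\operatorname{ht}(C)\le\operatorname{ht}(K)$.*
2. *If $C=\{y\mid f(y)\le0\}$ for a convex real-analytic function $f:\mathbb R^N\to\mathbb R$, then $\operatorname{ht}(C)\le1$.*

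*Proof.* For the first part, (1) gives $F_C(y)=\Lambda^{-1}(F_K(\Lambda y))$. If $F_C(y)\subsetneq F_C(y')$, then $\Lambda y\in F_K(\Lambda y')$, so $F_K(\Lambda y)\subseteq F_K(\Lambda y')$. This inclusion is strict because the preimages differ.

For the second part, let $F$ be a nonempty proper face. A point with $f<0$ is interior to $C$ and lies in no proper face. Hence $f$ vanishes on $F$, and by analyticity on $\operatorname{aff}F$. Thus $F=C\cap\operatorname{aff}F$ is an affine subspace, which contains no smaller nonempty face. ∎

**Example 1.** Lemma 1 and the known faces of the standard cones give the following bounds. Each remains valid after substituting affine expressions for the variables.

| Constraint | Height at most |
|---|---|
| Convex polynomial or convex analytic inequality | $1$ |
| $\lVert u\rVert_p\le\sigma$ with $1<p<\infty$, in any dimension | $2$ |
| Three-dimensional exponential or power cone | $3$ |
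| Linear matrix inequality of order $h$ | $h$ |
| Hyperbolicity cone of degree $h$ (see [17, 20]) | $h$ |
| Any convex constraint on $h$ variables | $h$ |

### 3.1 Separation by a single constraint

Fix a formulation of a polytope $P$ of positive dimension. For each vertex $v$, choose $y_v\in Q$ with $\pi(y_v)=v$.

Let $\ell$ be an affine function that is nonnegative on $P$. Write $G_t(\ell)$ for the smallest face of $C_t$ containing all $y_v$ with $\ell(v)=0$. It is empty if there is no such vertex.

**Definition 3.** The constraint $C_t$ *separates* the pair $(v,\ell)$ if $y_v\notin G_t(\ell)$.

**Lemma 2.** *If $\ell(v)>0$, then some constraint separates $(v,\ell)$.*

*Proof.* If $\ell$ vanishes at no vertex, every constraint separates the pair. Otherwise let $\bar y$ be the average of the points $y_u$ with $\ell(u)=0$. The face $F_{C_t}(\bar y)$ contains all these points, so it contains $G_t(\ell)$.

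Suppose that $y_v\in G_t(\ell)$ for all $t$. By (1), the point $y=\bar y+s(\bar y-y_v)$ lies in every $C_t$ for small $s>0$. It also lies in $E$, so $\pi(y)\in P$. But $\ell(\pi(y))=-s\,\ell(v)<0$, a contradiction. ∎

**Lemma 3.** *Suppose that $C_t$ separates $(v_1,\ell_1),\dots,(v_r,\ell_r)$ and that $\ell_j(v_i)=0$ whenever $i<j$. Then $\operatorname{ht}(C_t)\ge r-1$.*

*Proof.* For $1\le i\le r$, let
$$F_i=C_t\cap\bigcap_{j>i}G_t(\ell_j).$$
These are faces of $C_t$ with $F_1\subseteq\dots\subseteq F_r$, and $y_{v_i}\in F_i$. For $i<r$ we have $F_i\subseteq G_t(\ell_{i+1})$, so $y_{v_{i+1}}\notin F_i$. Hence the faces are nonempty and distinct. ∎

Neither lemma uses duality, so no closedness or strict feasibility is required.

## 4 Lower bounds for the correlation polytope

**Problem 1.** Given $n$ and $h$, how many constraints of height at most $h$ are needed in a formulation of $\mathrm{COR}(n)$?

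Fix a formulation with constraints $C_1,\dots,C_m$. We encode pairs of disjoint sets as words over $\Sigma=\{\mathsf 0,\mathsf A,\mathsf B\}$. For $\omega\in\Sigma^n$, put
$$a(\omega)=\{i\mid\omega_i=\mathsf A\},\qquad b(\omega)=\{i\mid\omega_i=\mathsf B\}.$$
Let $S_t$ be the set of words $\omega$ for which $C_t$ separates $\big(a(\omega)a(\omega)^T,\ \ell_{b(\omega)}\big)$. By (2) and Lemma 2,
$$S_1\cup\dots\cup S_m=\Sigma^n.\tag{3}$$

**Definition 4.** A *pattern* is a word $w\in\{\mathsf L,\mathsf R,*\}^n$. Its *star set* is $I(w)=\{i\mid w_i=*\}$. A word $\omega\in\Sigma^n$ *fits* $w$ if
$$w_i=\mathsf L\Rightarrow\omega_i\ne\mathsf B,\qquad w_i=\mathsf R\Rightarrow\omega_i\ne\mathsf A.$$
For $e\subseteq I(w)$, the word $\omega$ *realizes* $(w,e)$ if it fits $w$, equals $\mathsf A$ on $e$, and equals $\mathsf B$ on $I(w)\setminus e$.

Both lower bounds rest on the following lemma.

**Lemma 4.** *Let $w$ be a pattern and let $e_1,\dots,e_r\subseteq I(w)$ be distinct sets of size at most two. If each $(w,e_i)$ is realized by a word of $S_t$, then $\operatorname{ht}(C_t)\ge r-1$.*

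*Proof.* Order the sets by nonincreasing size, and let $\omega^i\in S_t$ realize $(w,e_i)$. Outside $I(w)$, the set $a(\omega^i)$ contains only $\mathsf L$-positions and $b(\omega^j)$ only $\mathsf R$-positions. Therefore
$$a(\omega^i)\cap b(\omega^j)=e_i\setminus e_j.$$
For $i<j$ this set has one or two elements. Now apply (2) and Lemma 3. ∎

### 4.1 Base case: heights well below the dimension

Say that $S\subseteq\Sigma^n$ *shatters* a pattern $w$ if every element of $\Sigma^{I(w)}$ is the restriction of a word of $S$ that fits $w$. For a pattern without stars, this means that some word of $S$ fits it.

**Lemma 5.** *Every $S\subseteq\Sigma^n$ shatters at least $|S|$ patterns.*

*Proof.* We use induction on the length of the words. Length zero is immediate.

For $\sigma\in\Sigma$, let $S^\sigma=\{\omega\in\Sigma^{n-1}\mid\omega\sigma\in S\}$. For every pattern $w$ of length $n-1$:

- if $S^{\mathsf 0}\cup S^{\mathsf A}$ shatters $w$, then $S$ shatters $w\mathsf L$;
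- if $S^{\mathsf 0}\cup S^{\mathsf B}$ shatters $w$, then $S$ shatters $w\mathsf R$;
- if $S^{\mathsf 0}\cap S^{\mathsf A}\cap S^{\mathsf B}$ shatters $w$, then $S$ shatters $w*$.

By induction it suffices to show that
$$|S^{\mathsf 0}|+|S^{\mathsf A}|+|S^{\mathsf B}|\ \le\ |S^{\mathsf 0}\cup S^{\mathsf A}|+|S^{\mathsf 0}\cup S^{\mathsf B}|+|S^{\mathsf 0}\cap S^{\mathsf A}\cap S^{\mathsf B}|.$$
A word outside $S^{\mathsf 0}$ contributes equally to both sides. A word in all three sets contributes three to each side. Any other word of $S^{\mathsf 0}$ contributes at most two to the left and exactly two to the right. ∎

**Theorem 1.** *In any formulation of $\mathrm{COR}(n)$, let $k_t$ be the largest integer with $k_t(k_t+1)/2\le\operatorname{ht}(C_t)$. Then*
$$\sum_{t=1}^m\ \sum_{i=0}^{k_t}\binom ni2^{n-i}\ \ge\ 3^n.$$

*Proof.* Suppose that $S_t$ shatters a pattern $w$ with $k$ stars. Then $S_t$ realizes $(w,e)$ for all $1+k+\binom k2$ sets $e\subseteq I(w)$ of size at most two. Lemma 4 gives $\operatorname{ht}(C_t)\ge k(k+1)/2$, so $k\le k_t$.

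There are $\binom ni2^{n-i}$ patterns with exactly $i$ stars. Hence Lemma 5 gives $|S_t|\le\sum_{i\le k_t}\binom ni2^{n-i}$, and the theorem follows from (3). ∎

**Corollary 1.** *If every constraint has height at most $h$, then*
$$m\ \ge\ \frac{(3/2)^n}{\sum_{i\le\sqrt{2h}}\binom ni}\ \ge\ \frac{(3/2)^n}{(n+1)^{\sqrt{2h}}}.$$
*If $h=o(n^2)$, then $m\ge(3/2)^{n-o(n)}$.*

*Proof.* We have $k_t\le\sqrt{2h}$. The sum $\sum_{i\le k}\binom ni$ is at most $(n+1)^k$, and it is $2^{o(n)}$ when $k=o(n)$. ∎

**Example 2.** For convex polynomial inequalities, second-order cones and other $p$-norm cones with $1<p<\infty$, we have $k_t\le1$. Any mixture of them therefore has at least $(3/2)^n/(1+n/2)$ constraints. With semidefinite blocks of order $n+1$, the order of the basic relaxation, at least $(3/2)^n\,2^{-O(\sqrt n\log n)}$ blocks are needed.

### 4.2 General case

Theorem 1 ceases to give an exponential bound when $k_t$ reaches $n/3$, that is, at height about $d/9$. To go further, we use that Lemma 4 needs much less than shattering. We look for a pattern in which almost all positions are stars and almost all pairs of stars are realized.

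For probability distributions $\mu,\nu$ on a finite set, put
$$\Delta(\mu,\nu)=\Big(\sum_u\big(\sqrt{\mu(u)}-\sqrt{\nu(u)}\big)^2\Big)^{1/2}.$$
This is a metric, and
$$\mu\{u\mid\nu(u)=0\}\ \le\ \Delta(\mu,\nu)^2\ \le\ \mathrm{KL}(\mu\,\Vert\,\nu).\tag{4}$$
The first inequality is immediate. The second follows from $-\ln x\ge1-x$ with $x=\sqrt{\nu(u)/\mu(u)}$.

**Lemma 6.** *Let $0<\delta\le1/4$ and $0<\eta\le\delta^2/4$. There are a set $J\subseteq[n]$ with $|J|\le2\ln m/\eta$ and an index $t$ such that*
$$\operatorname{ht}(C_t)+1\ \ge\ (1-3\delta)^2\Big(1-\frac{4\eta}{\delta^2}\Big)\binom{n-|J|}{2}.$$

*Proof.* Choose independent pairs $(\Omega_i,D_i)$, $i\in[n]$, with the following distribution.

| $(\Omega_i,D_i)$ | $(\mathsf A,\mathsf L)$ | $(\mathsf 0,\mathsf L)$ | $(\mathsf 0,\mathsf R)$ | $(\mathsf B,\mathsf R)$ |
|---|---|---|---|---|
| Probability | $\delta$ | $\delta$ | $\delta$ | $1-3\delta$ |

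The word $\Omega$ always fits the pattern $D$. Let $T$ be the least $t$ with $\Omega\in S_t$, which exists by (3). Note that $T$ is a function of $\Omega$ alone.

*Step 1: choosing $J$.* For $J\subseteq[n]$, put
$$\varphi(J)=H\big(T\mid D,\ (\Omega_l)_{l\notin J}\big).$$
Then $0\le\varphi(J)\le\ln m$. Start with $J=\emptyset$, and add two new elements to $J$ as long as some such addition increases $\varphi$ by more than $\eta$. The process stops with $|J|\le2\ln m/\eta$ and
$$\varphi(J\cup e)-\varphi(J)\le\eta\quad\text{for every two-element set }e\subseteq[n]\setminus J.\tag{5}$$

*Step 2: changing two letters.* Fix such a set $e=\{i,j\}$ and put
$$\xi=(\Omega_i,\Omega_j),\qquad\kappa=(D_i,D_j),$$
$$Z=\big((D_l)_{l\notin e},\ (\Omega_l)_{l\notin J\cup e}\big),\qquad U_e=(T,Z).$$
Since $Z$ is independent of $(\xi,\kappa)$,
$$\varphi(J\cup e)-\varphi(J)=\mathrm I(T;\xi\mid Z,\kappa)=\mathrm I(U_e;\xi\mid\kappa).$$

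The variable $U_e$ is a function of $\xi$ and of the pairs $(\Omega_l,D_l)$ with $l\notin e$. So its law given $(\xi,\kappa)$ depends only on $\xi$. Call this law $\mu^e_\xi$, and let $\nu^e_\kappa$ be the law of $U_e$ given $\kappa$. Then (5) reads
$$\sum_{\xi,\kappa}\Pr[\xi,\kappa]\ \mathrm{KL}(\mu^e_\xi\,\Vert\,\nu^e_\kappa)\le\eta.$$

Each of the four values
$$(\mathsf{BB},\mathsf{RR}),\quad(\mathsf{00},\mathsf{RR}),\quad(\mathsf{00},\mathsf{LL}),\quad(\mathsf{AA},\mathsf{LL})$$
of $(\xi,\kappa)$ has probability at least $\delta^2$. By (4), the squared distances between consecutive members of the sequence
$$\mu^e_{\mathsf{BB}},\quad\nu^e_{\mathsf{RR}},\quad\mu^e_{\mathsf{00}},\quad\nu^e_{\mathsf{LL}},\quad\mu^e_{\mathsf{AA}}$$
therefore sum to at most $\eta/\delta^2$. The triangle and Cauchy–Schwarz inequalities give
$$\Delta(\mu^e_{\mathsf{BB}},\mu^e_{\mathsf{AA}})^2\le4\eta/\delta^2.\tag{6}$$

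*Step 3: finding the pattern.* Call a pair $e\subseteq[n]\setminus J$ *good* for an outcome $(\Omega,D)$ if $\Omega$ equals $\mathsf B$ on $e$ and $\mu^e_{\mathsf{AA}}(U_e)>0$. By (4) and (6), each pair is good with probability at least $(1-3\delta)^2(1-4\eta/\delta^2)$. Fix an outcome of positive probability whose number of good pairs is
$$r\ \ge\ (1-3\delta)^2\Big(1-\frac{4\eta}{\delta^2}\Big)\binom{n-|J|}{2}.$$
Let $t$ be its value of $T$. Define a pattern $w$ by setting $w_l=*$ if $l\notin J$ and $\Omega_l=\mathsf B$, and $w_l=D_l$ otherwise.

Let $e$ be good. Then $e\subseteq I(w)$. There is also an outcome $(\Omega',D')$ of positive probability that has the same value of $U_e$ and in which $\Omega'$ equals $\mathsf A$ on $e$. Equality of $U_e$ has three consequences:

- $\Omega'\in S_t$;
- $\Omega'$ agrees with $\Omega$ outside $J\cup e$, so it equals $\mathsf B$ on $I(w)\setminus e$;
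- $D'$ agrees with $D$ outside $e$, so $\Omega'$ fits $w$.

Thus a word of $S_t$ realizes $(w,e)$ for each of the $r$ good pairs. By Lemma 4, $\operatorname{ht}(C_t)\ge r-1$. ∎

**Theorem 2.** *Let $0<\varepsilon\le1$ and $d=n(n+1)/2$. If every constraint in a formulation of $\mathrm{COR}(n)$ has height at most $(1-\varepsilon)d$, then*
$$m\ \ge\ \exp\big(2^{-18}\varepsilon^4n\big).$$

*Proof.* If $m=1$, Theorem 1 forces $k_1\ge n$, and so $\operatorname{ht}(C_1)\ge d$. Hence $m\ge2$.

Suppose that $\ln m<2^{-18}\varepsilon^4n$. Then $n>2^{18}\ln2/\varepsilon^4>10^5/\varepsilon$. Apply Lemma 6 with
$$\delta=\frac{\varepsilon}{24},\qquad\eta=\frac{\varepsilon\delta^2}{16}=\frac{\varepsilon^3}{9216}.$$
Both $(1-3\delta)^2$ and $1-4\eta/\delta^2$ are at least $1-\varepsilon/4$. Moreover,
$$|J|\le\frac{18432}{2^{18}}\,\varepsilon n\le\frac{\varepsilon n}{12}.$$
Since $2/(n+1)\le\varepsilon/60$, we have $n-|J|-1\ge(1-\varepsilon/10)(n+1)$. Therefore
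$$\binom{n-|J|}{2}\ \ge\ \frac{(n-|J|-1)^2}{2}\ \ge\ \Big(1-\frac\varepsilon5\Big)d.$$
Lemma 6 now gives a constraint of height at least
$$\Big(1-\frac\varepsilon4-\frac\varepsilon4-\frac\varepsilon5\Big)d-1=(1-0.7\varepsilon)d-1>(1-\varepsilon)d,$$
a contradiction. ∎

**Remark 1.** The proofs use only that $\pi(Q)$ contains the points $aa^T$ and satisfies the inequalities $\ell_b\ge0$. Both theorems therefore hold for every convex relaxation of $\mathrm{COR}(n)$ that implies these inequalities. They must be implied exactly, since one convex polynomial inequality can approximate a polytope arbitrarily well.

### 4.3 Tightness of the bounds

One constraint of height $d$, the polytope itself, is a formulation. So the threshold $d$ in Theorem 2 is optimal. Balas's formulation of a union of polytopes [2] shows that the exponent must also tend to zero with $\varepsilon$.

**Proposition 1.** *For $0\le k\le n$, the polytope $\mathrm{COR}(n)$ has a formulation with $2^{n-k}$ constraints of height at most $k(k+1)/2+1$.*

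*Proof.* For $s\in\{0,1\}^{n-k}$, let $P_s$ be the convex hull of the points $aa^T$ for which the last $n-k$ coordinates of $a$ equal $s$. On $P_s$, every entry is an affine function of the upper left $k\times k$ block. So the cone
$$K_s=\{(\lambda X,\lambda)\mid X\in P_s,\ \lambda\ge0\}$$
has dimension, and hence height, at most $k(k+1)/2+1$. The formulation is $X=\sum_sX_s$, $\sum_s\lambda_s=1$ and $(X_s,\lambda_s)\in K_s$ for all $s$. ∎

When $(1-\varepsilon)n\ge1$, the choice $k=\lfloor(1-\varepsilon)n\rfloor-1$ gives at most $2^{\varepsilon n+2}$ constraints of height at most $(1-\varepsilon)d$. The choice $k=0$ gives $2^n$ constraints of height one. For each fixed $\varepsilon>0$, the answer to Problem 1 is therefore $2^{\Theta(n)}$ throughout the range $1\le h\le(1-\varepsilon)d$.

## 5 Combination with polyhedral reductions

**Lemma 7.** *Suppose that $P$ is an affine image of a face of a polytope $P'$. Then every formulation of $P'$ gives a formulation of $P$ with the same constraints.*

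*Proof.* Add to $E$ the linear equation defining the face, and compose the affine maps. ∎

The cut polytope of $K_{n+1}$ is affinely isomorphic to $\mathrm{COR}(n)$ [6]. By [10], there is a graph $G_n$ with $O(n^2)$ vertices whose stable set polytope has a face that maps affinely onto $\mathrm{COR}(n)$. The same holds for the traveling salesman polytope on some number $q_n=O(n^2)$ of cities. Lemma 7 and Theorem 2 with $\varepsilon=1/2$ give the following.

**Corollary 2.** *Theorems 1 and 2 hold for the cut polytope of $K_{n+1}$. The stable set polytope of $G_n$ and the traveling salesman polytope on $q_n$ cities need $2^{\Omega(n)}$ constraints of height at most $n^2/4$.*

For the stable set polytope, the permitted height is again a constant fraction of the dimension.

## 6 Beyond the correlation polytope

For even $n$, let $\mathrm{PM}(n)$ be the convex hull of the perfect matchings of $K_n$. Write $\partial U$ for the set of edges leaving $U\subseteq[n]$. By Edmonds [7], $\mathrm{PM}(n)$ is described by the degree equations, nonnegativity, and the odd-set inequalities
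$$x(\partial U)-1\ge0\qquad(|U|\text{ odd}).$$
Rothvoss [19] proved that every formulation of $\mathrm{PM}(n)$ by halfspaces has $2^{\Omega(n)}$ constraints. We show that this extends to convex polynomial inequalities but not to constraints of height two.

### 6.1 Linearization of analytic inequalities

**Theorem 3.** *Let $P=\pi(Q)$ be a polytope, where*
$$Q=\{y\in E\mid f_1(y)\le0,\dots,f_m(y)\le0\}$$
*and each $f_t:\mathbb R^N\to\mathbb R$ is convex and real-analytic. Let $\ell_1,\dots,\ell_r\ge0$ be valid affine inequalities defining nonempty faces $F_1,\dots,F_r$ of $P$. Suppose that at most $g$ of these faces are pairwise disjoint. Then there is a polyhedron $Q'\supseteq Q$, defined by equations and at most $gm$ linear inequalities, on which every $\ell_j\circ\pi$ is nonnegative.*

*Proof.* Replace $E$ by $\operatorname{aff}Q$. A function $f_t$ that vanishes on $Q$ then vanishes on $E$ by analyticity, and we discard it. Each remaining function is negative at some point of $Q$. At the average of these points all of them are negative, so Slater's condition holds.

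Let
$$\tau_{t,y}(z)=f_t(y)+\langle\nabla f_t(y),z-y\rangle$$
be the tangent of $f_t$ at $y$. By convexity $\tau_{t,y}\le f_t$, so $\tau_{t,y}\le0$ on $Q$.

The minimum of $\ell_j\circ\pi$ on $Q$ is zero and is attained on the convex set $Q_j=Q\cap\pi^{-1}(F_j)$. By the Lagrange multiplier theorem [18, Theorem 28.2], there are $\lambda_{jt}\ge0$ with
$$\ell_j\circ\pi+\sum_t\lambda_{jt}f_t\ge0\quad\text{on }E.$$
At every $y\in Q_j$ this forces $\lambda_{jt}f_t(y)=0$ for all $t$. The left side thus attains its minimum, zero, at $y$. Its tangent at $y$ vanishes on $E$:
$$\ell_j\circ\pi+\sum_t\lambda_{jt}\tau_{t,y}=0\quad\text{on }E.\tag{7}$$

Suppose that $\lambda_{jt}>0$, so that $f_t$ vanishes on $Q_j$. Take $y,y'\in Q_j$, and let $\tau$ be the tangent of $f_t$ at their midpoint. The function $f_t-\tau$ is nonnegative, affine on $[y,y']$, and zero at the midpoint. It is therefore zero at $y$ and $y'$, which are then global minimizers. Hence $\tau_{t,y}=\tau=\tau_{t,y'}$. Denote this common tangent on $Q_j$ by $\tau_t^j$.

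If $F_j$ meets $F_{j'}$, then $Q_j$ meets $Q_{j'}$, so $\tau_t^j=\tau_t^{j'}$ whenever both are defined. For each $t$ there are thus at most $g$ distinct functions $\tau_t^j$. Define $Q'\subseteq E$ by the inequalities $\tau_t^j\le0$ and apply (7). ∎

**Corollary 3.** *Every formulation of $\mathrm{PM}(n)$ by convex polynomial or convex analytic inequalities has $2^{\Omega(n)}$ inequalities. The same holds for the traveling salesman polytope on $n$ cities.*

*Proof.* Let $U,U'$ be odd sets. Exactly two of the four sets
$$U\cap U',\qquad[n]\setminus(U\cup U'),\qquad U\setminus U',\qquad U'\setminus U$$
are odd, either the first two or the last two. Join the two odd sets by one edge, and match all other vertices within the four sets. The resulting matching has exactly one edge in $\partial U$ and exactly one in $\partial U'$.

So the odd-set faces intersect pairwise, and Theorem 3 applies with $g=1$. Adding the degree equations and nonnegativity to $Q'$ gives a formulation with at most $m+\binom n2$ halfspaces. Rothvoss's theorem gives $m=2^{\Omega(n)}$.

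Finally, $\mathrm{PM}(n)$ is a projection of a face of the traveling salesman polytope on $q$ cities for every $q\ge3n$ [21], so Lemma 7 applies. ∎

### 6.2 A small formulation with norm cones

The next construction uses Yannakakis's observation [21] that two crossing edges certify that an odd-set inequality is slack.

**Theorem 4.** *For even $n\ge6$, the polytope $\mathrm{PM}(n)$ has a formulation with $O(n^4)$ constraints, each a halfspace or a $p$-norm cone constraint with $p=n^2$.*

*Proof.* For each unordered pair $\rho$ of disjoint edges, let $\mathcal U_\rho$ be the family of odd sets $U$ with $\rho\subseteq\partial U$. Introduce variables $y^\rho\in\mathbb R^{\mathcal U_\rho}$ and $\sigma_\rho\in\mathbb R$. Impose the degree equations, $x\ge0$, and
$$x(\partial U)-1=\sum_{\rho\subseteq\partial U}y^\rho_U\quad\text{for all odd }U,\tag{8}$$
$$\lVert\sigma_\rho\mathbf 1-y^\rho\rVert_p\le\sigma_\rho\quad\text{for all }\rho.\tag{9}$$
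Constraint (9) implies $y^\rho\ge0$. So every feasible $x$ lies in $\mathrm{PM}(n)$.

By convexity it remains to lift each perfect matching $M$. Let $c_U=|M\cap\partial U|$, an odd number.

- If $\rho\not\subseteq M$, put $y^\rho=0$ and $\sigma_\rho=0$.
- If $\rho\subseteq M$, put $y^\rho_U=2/c_U$ for $U\in\mathcal U_\rho$, and $\sigma_\rho=1$.

The right side of (8) is then $\binom{c_U}2\cdot2/c_U=c_U-1$, as required. In the second case $3\le c_U\le n/2$, so each coordinate of $\mathbf 1-y^\rho$ lies in $[0,1-1/n]$. Hence
$$\lVert\mathbf 1-y^\rho\rVert_p^p\le2^n(1-1/n)^{n^2}\le(2/e)^n\le1,$$
and (9) holds. ∎

**Remark 2.** This formulation has exponentially many variables, so it is not an efficient program. It shows that Definition 1 permits formulations with exponentially fewer constraints than any linear one. By Example 2, the same constraints give no subexponential formulation of the cut polytope.

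## 7 Conclusion

A formulation of the cut polytope with subexponentially many convex constraints must contain one whose height is $1-o(1)$ times the dimension of the polytope. This holds for every kind of convex constraint and any number of variables. For heights $o(n^2)$, the base $3/2$ of Kaibel and Weltge persists. For matchings, convex polynomial inequalities are still needed in exponential number, while polynomially many norm cones suffice.

Two questions remain. At height $(1-\varepsilon)d$, the optimal exponent lies between $\Omega(\varepsilon^4n)$ and $O(\varepsilon n)$, and we do not know its dependence on $\varepsilon$. It is also open whether the traveling salesman polytope on $q$ cities needs $2^{\Omega(q)}$ constraints of bounded height, where Corollary 2 gives $2^{\Omega(\sqrt q)}$.
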